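\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\AJ}{\operatorname{AJ}}

\begin{document}

\title[Divided powers]{Divided powers in the Chow ring of abelian varieties
defined over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be an abelian variety over $\overline{\F}_p$. We show that, away from
$p$, the $n$-th power of any cycle of positive codimension is divisible by
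$n!$ in the Chow ring, and that this ring has divided powers up to elements of
order $2$. The divisibility holds already over all sufficiently large finite
fields of definition. The proof includes the integral Tate conjecture for
1-cycles on $X$ at every prime $\ell\neq p$. The case $\ell=2$ gives a
decomposition of the diagonal for every smooth cubic threefold over
$\overline{\F}_p$, $p$ odd.
\end{abstract}
\maketitle

\section{Introduction}
Let $x$ be a cycle of positive codimension on an abelian variety $X$ of
dimension $g$. As the cohomology of $X$ is an exterior algebra, the cohomology
class of $x^n$ is divisible by $n!$. B. Kahn asked whether this comes from
divided powers on the cycles themselves. Esnault \cite{Es} exhibited a line
bundle $L$ on an abelian surface over $\C(t)$ for which $L^2$ is not divisible
by $2$. Over finite fields, on the other hand, she proved several divisibility
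theorems for the 0-cycle $L^g$, and suggested that these fields behave better.

We now know that divisibility fails even over $\C$, by the work of Engel, de
Gaay Fortman and Schreieder \cite{EGS}, and that it fails there at every prime
when $g$ is large \cite{ES}. The known positive results restrict the variety,
the coefficients or the cycle theory. Moonen and Polishchuk \cite{MP} treat
hyperelliptic Jacobians, up to a power of $2$. Fourier duality for general $X$
is available after inverting $(2g+1)!$ \cite{HH}. Kahn \cite{Ka} constructs
divided powers on \'etale Chow groups over a separably closed field, away from
the characteristic and modulo elements of order $2$.

In this note we answer the question, away from $p$, for the ordinary Chow ring
of every abelian variety over $\overline{\F}_p$. In all codimensions, $x^n$ is
divisible by $n!$ in $CH^*(X)[1/p]$, and modulo an ideal killed by $2$ this
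ring has divided powers and a Fourier transform (Theorem \ref{main}). The
divisibility, and the divided powers away from $2p$, exist already over all
finite fields containing a suitable field of definition (Theorem
\ref{finite}).

The method is to construct the kernel of the Fourier transform as the
exponential of a 1-cycle for the Pontryagin product. This idea is due to Moonen
and Polishchuk \cite{MP}, and was developed in cohomology by Beckmann and de
Gaay Fortman \cite{BG}. It meets two obstacles, both real over $\C$. The
1-cycle need not exist, and if it exists, the modified diagonal of Gross and
Schoen \cite{GS} prevents the transform from being multiplicative. To remove
them, we show that for all $\ell\ne p$ the integral Tate conjecture holds for
1-cycles on $X$ and the $\ell$-adic Abel-Jacobi map on 1-cycles is surjective
(Theorem \ref{one}). The second assertion makes the modified diagonal
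infinitely divisible (Theorem \ref{diag}).

The first assertion was known in dimension $3$ \cite{To} and for products of
Jacobians \cite{BG}. Schoen \cite{S2} deduced it, for all smooth projective
varieties, from the Tate conjecture for divisors on all surfaces. For earlier
work on the second one, see \cite{S1}, \cite{S3}, \cite{SS}. From Schoen we take
the idea of using monodromy and the Chebotarev theorem to force Tate classes on
special members of a family of surfaces. Our surfaces are \'etale quotients of
the square of a curve, so Tate's theorem \cite{Ta} applies to them and no
conjecture is needed. The prime $2$ requires a separate argument. It is the
prime which matters for cubic threefolds (Corollary \ref{cubic}).

We obtain nothing at the prime $p$, and we do not control the finite field of
definition (see Remark \ref{limits}).

\section{Divisors on a family of surfaces}\label{surf}
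We write $\F=\overline{\F}_p$ and fix a prime $\ell\neq p$. Varieties are over
$\F$ unless stated otherwise. For $W$ proper and $W'\subset W$ closed,
$H_i(W,W')$ is the $\ell$-adic homology, that is, the Pontryagin dual of
$H^i_c(W\setminus W',\Q_\ell/\Z_\ell)$. A subscript $\Q$ means $\otimes\Q$. We
trivialize $\Z_\ell(1)$. A homology class is called a \emph{Tate class} if its
rational image is multiplied by $q$ under the arithmetic Frobenius of some field
of definition $\F_q$. Classes of 1-cycles are Tate classes.

Let $X$ be an abelian variety of dimension $g\geq 2$. Put $T=H_1(X)$ and
$V=T_\Q$, so that $H_i(X)=\wedge^iT$. Cut $X$ down to a smooth surface $Z$ by
$g-2$ general hyperplane sections. Choose a very ample linear system $\PP$ on
$Z$ whose smooth members have genus $h\geq g+3$ and whose general singular
member has a single node \cite[XVII]{SGA7}. The singular members form an
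irreducible subvariety of $\PP$. Let $B$ be its complement, and let $C$ be the
curve given by a point $b\in B(\F)$.

Let $m$ be a power of $\ell$ and $G=X[m]$. Denote by $\tilde C\subset\tilde Z$
the inverse images of $C\subset Z$ under multiplication by $m$. By the weak
Lefschetz theorem they are connected, $H_1(\tilde Z)=T$, and
$H_1(\tilde C)\to T$ is onto. We define
\begin{gather*}
Y=\{(x_1,x_2,a)\in X^3 : x_1-x_2=ma\},\\
Y_1=\{x_1\in C\},\qquad Y_2=\{x_2\in C\},\qquad S=Y_1\cap Y_2 .
\end{gather*}
The coordinates $(x_1,a)$ identify $Y$ with $X\times X$ and $Y_1$ with
$C\times X$. On the other hand, $(u,v)\mapsto(mu,mv,u-v)$ presents $Y$ as the
quotient of $X\times X$ by the diagonal action of $G$. The inverse images of
$Y_1$, $Y_2$ and $S$ are $\tilde C\times X$, $X\times\tilde C$ and
$\tilde C\times\tilde C$. The exchange of $u$ and $v$ induces the involution
$\iota(x_1,x_2,a)=(x_2,x_1,-a)$.

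Every Tate class in $H_2(S)$ is the class of a divisor with
$\Z_\ell$-coefficients. Indeed, this holds rationally by Tate's theorem
\cite{Ta} for $\tilde C\times\tilde C$, and the cokernel of the cycle map for
divisors is torsion free by the Kummer sequence.

\begin{lem}\label{conn}
One has $H_i(Y,Y_1\cup Y_2)=0$ for $i\leq 3$.
\end{lem}
\begin{proof}
Put $U=X\setminus\tilde C$. Then $H^i_c(U,\Z/\ell)=0$ for $i\leq1$, so
$H^i_c(U\times U,\Z/\ell)=0$ for $i\leq 3$. By the Hochschild-Serre spectral
sequence, the same holds for $(U\times U)/G=Y\setminus(Y_1\cup Y_2)$.
\end{proof}

The Mayer-Vietoris sequence therefore gives an exact sequence, which defines
$K$, and a surjection:
\begin{gather}
0\to K\to H_2(S)\to H_2(Y_1)\oplus H_2(Y_2)
\xrightarrow{i_{1*}-i_{2*}}H_2(Y),\label{mv}\\
\kappa:\ K=\frac{H_3(Y_1\cup Y_2)}{H_3(Y_1)+H_3(Y_2)}\twoheadrightarrow
\frac{H_3(Y)}{i_{1*}H_3(Y_1)+i_{2*}H_3(Y_2)}.\label{kappa}
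\end{gather}
These groups and maps are the fibres at $b$ of local systems on $B$ and of
morphisms between them. So we may transport classes along an \'etale path from
$b$ to another point $b'\in B(\F)$. This does not change their images in the
homology of $Y$ or of $X$. The goal of this section is

\begin{prop}\label{dense}
Let $\phi\in K_\Q$ satisfy $\iota\phi=\pm\phi$, and let $K'\subset K$ be a
subgroup of finite index. There is $\phi'\in K'$ such that $\phi+\phi'$ becomes
a Tate class after transport to some point of $B(\F)$.
\end{prop}

Put $N=\Ker(H_1(\tilde C)_\Q\to V)$. This is the rational Tate module of an
abelian subvariety of the Jacobian, so the intersection form is nondegenerate
on it. By the K\"unneth formula,
\begin{equation}\label{KN}
K_\Q=(N\otimes N)^G=\End_G(N),
\end{equation}
and $\iota$ corresponds, up to sign, to the adjoint
$\phi\mapsto\phi^\dagger$. Over $\overline{\Q}_\ell$ we decompose $N$ into
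eigenspaces $N_\chi$ for the characters of $G$. The dual of $N_\chi$ is
$N_{\chi^{-1}}$. Its dimension is $2h-2$ if $\chi\neq1$ and $2h-2g$ if $\chi=1$,
hence at least $6$.

\begin{lem}\label{mono}
Let $\Gamma$ be the image of $\pi_1(B,b)$ in $GL(N)$, and $\mathfrak m$ its Lie
algebra. Then
\[
\mathfrak m\otimes\overline{\Q}_\ell=
\prod_{\{\chi,\chi^{-1}\},\ \chi^2\neq1}\mathfrak{sl}(N_\chi)\times
\prod_{\chi^2=1}\mathfrak{sp}(N_\chi).
\]
\end{lem}
\begin{proof}
We first show that $\End_\Gamma(N)$ is spanned by $G$. A point of the blow-up of
$Z\times Z$ along the diagonal defines a subscheme of length $2$ of $Z$. The
members of $\PP$ containing this subscheme form a projective bundle over the
blow-up. Let $W$ be its pull-back along $\tilde Z\times\tilde Z\to Z\times Z$.
It is smooth and projective, and over $B$ it is the family of the surfaces
$\tilde C\times\tilde C$. By the global invariant cycle theorem \cite{De}, the
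monodromy invariants in $H^2(\tilde C\times\tilde C,\Q_\ell)$ come from
$H^2(W,\Q_\ell)$. This group is spanned by the hyperplane class of $\PP$, by
$H^2(\tilde Z\times\tilde Z,\Q_\ell)$, and by the exceptional divisors. The
first restricts to $0$. Classes of the second kind act as $0$ on $N$, because
their action factors through $H_1(\tilde Z)_\Q=V$. The exceptional divisors
restrict to the graphs of the elements of $G$. Since any $\Gamma$-endomorphism
of $N$ extends by zero on $N^\perp$, the claim follows. As $N$ is semisimple
\cite[3.4.1]{De}, the $N_\chi$ are irreducible and pairwise non-isomorphic.

Next, consider the general singular member of $\PP$. Its inverse image in
$\tilde Z$ has one $G$-orbit of nodes. By the Picard-Lefschetz formula
\cite[XV]{SGA7}, inertia acts through operators $1+t\nu$, where
\[
\nu(v)=\sum_{\tau\in G}\langle v,\tau\delta\rangle\tau\delta,\qquad \nu^2=0,
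\]
and $\delta$ is a vanishing cycle. The rank of $\nu$ on each $N_\chi$ is at most
$1$. By purity and the simple connectedness of $\PP$, the conjugates of inertia
generate $\Gamma$ topologically. So the Zariski closure $M$ of $\Gamma$ is
connected and generated by unipotent groups. Being reductive, it is semisimple,
and therefore $\mathfrak m=\operatorname{Lie}M$. The image of $M$ in
$GL(N_\chi)$ is irreducible and generated by one-parameter groups of
transvections. Hence it is $SL(N_\chi)$ or $Sp(N_\chi)$ \cite{Mc}. The second
case occurs exactly when $N_\chi$ is self-dual, that is when $\chi^2=1$.

Thus each $N_\chi$ is a standard representation of one simple factor of
$\mathfrak m\otimes\overline{\Q}_\ell$. If $\chi$ and $\chi'$ belong to the same
factor, then $N_{\chi'}$ is isomorphic to $N_\chi$ or to its dual, so
$\chi'=\chi^{\pm1}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
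Let $k$ be a finite field over which all the data and all points of $G$ are
defined. The image $\Pi$ of $\pi_1(B_k,b)$ in $GL(N)$ consists of similitudes
commuting with $G$. Under \eqref{KN}, its action on $K_\Q(-1)$ is conjugation.
Frobenius elements are dense in $\Pi$ by the Chebotarev theorem. The image of
$\phi+K'$ is an open subset $\Omega$ of $K_\Q$. So it suffices to find a
nonempty open set of elements $\gamma\in\Pi$, each of which commutes with some
element of $\Omega$.

Write $\phi^\dagger=\epsilon\phi$ with $\epsilon=\pm1$. A general solution of
this equation is semisimple, so after moving $\phi$ in $\Omega$ we may assume
that $\phi$ is semisimple. We claim that some $s\in\mathfrak m$ commutes with
$\phi$ and has simple eigenvalues on each $N_\chi$. This is a Zariski open
condition on the centralizer of $\phi$ in $\mathfrak m$, so we may check it over
$\overline{\Q}_\ell$, one factor at a time. If $\chi^2\neq1$, diagonalize $\phi$
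on $N_\chi$. If $\chi^2=1$ and $\epsilon=-1$, put $\phi$ in a Cartan subalgebra
of $\mathfrak{sp}(N_\chi)$. If $\chi^2=1$ and $\epsilon=1$, the eigenspaces of
$\phi$ are mutually orthogonal symplectic spaces, and we take $s$ general in the
product of their symplectic Lie algebras.

For $j$ large, $\gamma_0=\exp(\ell^js)$ lies in $\Gamma$, commutes with $\phi$,
and has simple eigenvalues on each $N_\chi$. Therefore $\phi=P(\gamma_0)$ for
a polynomial $P$ with coefficients in $\Q_\ell[G]$. For $\gamma\in\Pi$ close to
$\gamma_0$, the element
\[
\tfrac12\bigl(P(\gamma)+\epsilon P(\gamma)^\dagger\bigr)
\]
lies in $\Omega$. It commutes with $\gamma$, since $\gamma^\dagger$ is a scalar
multiple of $\gamma^{-1}$.
\end{proof}

\section{1-cycles}
Let $W$ be smooth and projective, and let $z$ be a homologically trivial 1-cycle
on $W$ with $\Z_\ell$-coefficients and support $|z|$. In the exact sequence
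\[
0\to H_3(W)\to H_3(W,|z|)\to H_2(|z|)\to H_2(W),
\]
choose $w\in H_3(W,|z|)$ with boundary $z$. The eigenvalues of Frobenius on
$H_3(W)_\Q$ have absolute value $q^{3/2}$. So there is a unique Tate class
$w^0\in H_3(W,|z|)_\Q$ with boundary $z$. We set
\[
\AJ(z)=w-w^0\in H_3(W)\otimes\Q_\ell/\Z_\ell
=\varinjlim_q H^1(\F_q,H_3(W)(-1)).
\]
Up to sign, this is the $\ell$-adic Abel-Jacobi map \cite[\S9]{Ja}. It factors
through rational equivalence and commutes with correspondences.

\begin{thm}\label{one}
Let $X$ be an abelian variety over $\F$, and let $\ell\neq p$ be any prime.
\begin{enumerate}
\item Every Tate class in $H_2(X)=H^{2g-2}(X,\Z_\ell(g-1))$ is the class of an
element of $CH_1(X)\otimes\Z_\ell$.
\item The map $\AJ$ is surjective onto $H_3(X)\otimes\Q_\ell/\Z_\ell$.
\end{enumerate}
\end{thm}
There is nothing to prove for $g\leq1$, so we use the notation of Section
\ref{surf}. The cycles will be images of divisors under $a:S\to X$.

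\begin{proof}[Proof of (1)]
Let $\alpha\in\wedge^2T$ be a Tate class, and let $\hat\alpha\in T\otimes T$ be
its image under $t\wedge t'\mapsto t\otimes t'-t'\otimes t$. Let
$\sigma:V\to H_1(C)_\Q$ be the section of $H_1(C)_\Q\to V$ whose image is
orthogonal to the kernel. Choose $m$ so large that $m'=m/2$ lies in $2\Z_\ell$
and $m'\sigma(T)\subset H_1(C)$. In the coordinates $(x_1,a)$, we define
\[
y_1=\bigl(0,(m'\sigma\otimes1)\hat\alpha,\alpha\bigr)\in
H_2(Y_1)=H_2(C)\oplus(H_1(C)\otimes T)\oplus\wedge^2T .
\]
Consider the maps $d,j:T\to H_1(Y)$ given in the coordinates $(x_1,x_2,a)$ by
\[
d(t)=(t,t,0),\qquad j(t)=(m't,-m't,t).
\]
The image of $y_1$ in $H_2(Y)$ is
\begin{equation}\label{y}
y=j_*\alpha-m'^2d_*\alpha .
\end{equation}
Since $\iota d=d$ and $\iota j=-j$, the class $y$ is invariant under $\iota$. By
\eqref{mv}, the pair $(y_1,\iota y_1)$ lifts to a class $\phi\in H_2(S)$, and
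$a_*\phi=\alpha$.

Suppose that $\phi$ can be chosen invariant under $\iota$. The intersection form
of $S$ is nondegenerate on $K_\Q$ by \eqref{KN}. So we can write
$\phi=\phi_c+\phi_v$ rationally, with $\phi_v\in K_\Q$ invariant and
$\phi_c\in K_\Q^\perp$. The local system $K_\Q^\perp$ injects into
$H_2(Y_1)_\Q\oplus H_2(Y_2)_\Q$. For $k$ large, $(y_1,\iota y_1)$ is fixed by
$\pi_1(B_k,b)$ after the twist by $\Q_\ell(-1)$. Hence $\phi_c$ is a Tate class
at every point of $B$. By Proposition \ref{dense} applied to $\phi_v$, there is
$\phi'\in K$ such that $\phi+\phi'$ becomes a Tate class at some point $b'$.
It is then the class of a divisor, whose image under $a$ has class $\alpha$.

It remains to find an invariant $\phi$. For $\ell$ odd, take
$(\phi+\iota\phi)/2$. From now on $\ell=2$, so $p$ is odd. For a proper variety
$W$ with an involution $\iota$, let $\pi:W\to\bar W$ be the quotient. The trace
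$f\mapsto f+\iota f$, from $\pi_*(\Q_2/\Z_2)$ to $\Q_2/\Z_2$, induces a transfer
$\pi^!:H_i(\bar W)\to H_i(W)$. It is also defined for pairs, it commutes with
equivariant maps, and it satisfies $\iota\pi^!=\pi^!$ and
$\pi^!\pi_*=1+\iota$.

\emph{The class $y$ is a transfer.} The second term of \eqref{y} is twice an
invariant class, hence a transfer. The map $j$ comes from an equivariant
morphism $(X,-1)\to(Y,\iota)$. So it suffices to see that
$\pi^!:H_2(X/\pm1)\to H_2(X)$ is onto. Lift $X$ to characteristic $0$ \cite{NO}.
Blowing up the points of order dividing $2$ resolves $X/\pm1$ over the base,
with projective spaces as exceptional divisors. Thus the homology of $X/\pm1$
commutes with specialization, and we may work over $\C$. There $H_2(X)$ is
generated by real subtori of dimension $2$, and each of them is the transfer of
its quotient, a sphere. We write $y=\pi^!\bar y$.

\emph{The class $\bar y$ comes from $\bar S$.} Put
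$O=Y\setminus(Y_1\cup Y_2)$. The fixed locus of $\iota$ in $O$ is
$F=(X\setminus C)\times X[2]$. With coefficients in $\Z/2$, we have
$H^i_c(O)=0$ for $i\leq3$ and $H^i_c(F)=0$ for $i\leq1$. So
$H^i_c(O\setminus F)=0$ for $i\leq2$, and the same holds for the free quotient
$\bar O\setminus F$. Moreover the composite
\[
H^2_c(F)\to H^3_c(\bar O\setminus F)\to H^3_c(O\setminus F)
\]
is injective. It follows that $H^2_c(\bar O)=0$. As $\pi$ maps $Y_1\setminus S$
isomorphically onto $\pi(Y_1\cup Y_2)\setminus\bar S$, we conclude that
\[
\pi_*:H_2(Y_1,S)\to H_2(\bar Y,\bar S)
\]
is onto. Let $\pi_*w$ be the image of $\bar y$. Then $w+\iota w$ is the image of
$y$ in $H_2(Y,S)$, which is zero since $y$ comes from $S$. But
\[
H_2(Y_1,S)\oplus H_2(Y_2,S)=H_2(Y_1\cup Y_2,S)\to H_2(Y,S)
\]
is injective by Lemma \ref{conn}. Thus $w=0$, and $\bar y$ lifts to
$H_2(\bar S)$.

The transfer of such a lift is an invariant class $\phi_0\in H_2(S)$ which maps
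to $y$. Its image in $H_2(Y_1)$ is $y_1-c$ with $i_{1*}c=0$. By \eqref{mv},
$(c,0)$ lifts to a class $\phi_1\in H_2(S)$. Then
$\phi=\phi_0+\phi_1+\iota\phi_1$ is an invariant lift of $(y_1,\iota y_1)$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $L\subset\wedge^3V$ be the inverse image of the image of $\AJ$. For a point
$x\in V/T\subset X(\F)$, the cycle $(C+x)-C$ has invariant $\pm[C]\wedge x$. So
$L$ contains
\[
L_0=\wedge^3T+[C]\wedge V .
\]
The isogeny $(x_1,x_2):Y\to X\times X$ gives a decomposition
\[
H_3(Y)_\Q=\bigoplus_{r=0}^3H_{(r)},\qquad
H_{(r)}=\wedge^rV\otimes\wedge^{3-r}V .
\]
Define $\lambda:H_3(Y)_\Q\to\wedge^3V$ to be $a_*$ on $H_{(0)}\oplus H_{(1)}$
and $0$ on $H_{(2)}\oplus H_{(3)}$. The image of $H_3(Y_1)_\Q$ lies in
$H_{(0)}+H_{(1)}+[C]\otimes V$, and that of $H_3(Y_2)_\Q$ lies in
$V\otimes[C]+H_{(2)}+H_{(3)}$. Therefore
\begin{equation}\label{lambda}
\lambda i_{1*}\equiv a_*,\qquad\lambda i_{2*}\equiv0\pmod{[C]\wedge V}.
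\end{equation}
Together with \eqref{kappa}, this yields a homomorphism
$\mu=\lambda\kappa:K\to\wedge^3V/L_0$. It commutes with transport, and its
kernel has finite index.

Let $E$ be a divisor on $S$ with class in $K$. For $i=1,2$, choose
$w_i\in H_3(Y_i,|E|)$ with boundary $E$, and put
$\xi_i=w_i-w_i^0\in H_3(Y_i)_\Q$. The class $w_1-w_2\in H_3(Y_1\cup Y_2)$
represents $[E]\in K$. By uniqueness, $w_1^0$ and $w_2^0$ have the same image in
$H_3(Y,|E|)_\Q$. So the image of $w_1-w_2$ in $H_3(Y)_\Q$ is
$i_{1*}\xi_1-i_{2*}\xi_2$. By \eqref{lambda},
\[
\mu([E])=a_*\xi_1=\AJ(a_*E)\quad\text{in }\wedge^3V/L_0 .
\]
This holds at every point of $B$. For $\phi\in K$, apply Proposition
\ref{dense} to $\phi+\iota\phi$ and to $\phi-\iota\phi$, with $K'=\Ker\mu$. We
obtain $2\mu(\phi)\in L/L_0$. As $\kappa$ is onto, $L$ contains
$2\lambda(H_3(Y))$.

Finally, let $\xi\in\wedge^3T$. Since $a=(x_1-x_2)/m$ on $H_1(Y)_\Q$, the
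component of $d_*\xi$ in $H_{(r)}$ is mapped by $a_*$ to
$(-1)^{3-r}\binom3r m^{-3}\xi$. Hence $\lambda(d_*\xi)=2m^{-3}\xi$, and $L$
contains $4m^{-3}\wedge^3T$. As $m$ is an arbitrary power of $\ell$, we get
$L=\wedge^3V$.
\end{proof}

\begin{cor}\label{cubic}
Let $p$ be odd. Every smooth cubic threefold over $\F$ has an integral
decomposition of the diagonal, that is, its group $CH_0$ is universally trivial.
\end{cor}
\begin{proof}
By Mboro's extension \cite[Theorems 1.1 and 1.3]{Mb} of a criterion of Voisin
\cite{Vo}, this holds if and only if the class $\theta^4/4!$ on the intermediate
Jacobian is the class of a 1-cycle with $\Z_2$-coefficients. This is the case by
Theorem \ref{one}.
\end{proof}

\section{Divisibility of the modified diagonal}
We put $\Lambda=\Z[1/p]$ and $A(W)=CH(W)\otimes\Lambda$. Let $D(W)$ be the
largest divisible torsion subgroup of $A(W)$. It is graded and preserved by all
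homomorphisms. Any bilinear product of an element of $D$ with a torsion class
is zero.

Now let $C$ be any smooth connected projective curve, with a point $o$. For a
nonempty subset $I\subset\{1,\dots,r\}$, let $\Delta_I\subset C^r$ be the curve
on which the coordinates in $I$ are equal and the other ones are $o$. The
modified diagonal is
\[
\Delta_r=\sum_I(-1)^{r-|I|}\Delta_I\in A_1(C^r).
\]
It is homologically trivial for $r\geq3$ \cite{GS}.

\begin{thm}\label{diag}
One has $\Delta_3\in D(C^3)$ and $\Delta_4=0$.
\end{thm}
\begin{proof}
We use two known results. By Soul\'e \cite{So}, the cycle map on 1-cycles with
$\Q_\ell$-coefficients is injective for a product of curves over a finite
field. By Colliot-Th\'el\`ene, Sansuc and Soul\'e \cite[Th\'eor\`eme 4]{CSS},
for $W$ smooth and projective over a finite field, the map
$CH^2(W)\to H^4(W,\Z_\ell(2))$ is injective on $\ell$-primary torsion. So the
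homologically trivial part of $CH_1(C^3)\otimes\Z_\ell$ is the $\ell$-primary
torsion $CH_1(C^3)\{\ell\}$, and
\[
\AJ:CH_1(C^3)\{\ell\}\to H_3(C^3)\otimes\Q_\ell/\Z_\ell
\]
is injective.

It is also surjective. Let $J$ be the Jacobian. A Poincar\'e divisor on
$J\times C$ is a correspondence inducing $H_1(J)\cong H_1(C)$. By Theorem
\ref{one} (2) for $J^3$, the image of $\AJ$ contains the K\"unneth component
$H_1(C)^{\otimes3}\otimes\Q_\ell/\Z_\ell$. The other components are reached by
the cycles $C\times(x-o)\times o$ and their permutations. Thus
$CH_1(C^3)\{\ell\}$ is divisible for every $\ell\neq p$. Since $\Delta_3$ is
torsion, it lies in $D(C^3)$.

Next, view $\Delta_3$ as a correspondence $\Theta$ from $C$ to $C^2$. It is the
sum of the graphs of $x\mapsto(x,x),(x,o),(o,x),(o,o)$ with signs $+,-,-,+$,
minus $o\times\Delta_2$. Apply $\Theta\times\mathrm{id}$ to
$\Delta_3\in A_1(C\times C^2)$. The four graphs give $\Delta_4$. The last term
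gives $0$, because the restriction of $\Delta_3$ to $o\times C^2$ is
$(1-1-1+1)[(o,o)]=0$. So $\Delta_4=(\Theta\times\mathrm{id})_*\Delta_3$. This
vanishes, as $\Theta$ is torsion and $\Delta_3\in D(C^3)$.
\end{proof}

Given morphisms $f_1,\dots,f_r$ from $C$ to abelian varieties with $f_i(o)=0$,
we write
\[
\langle f_1,\dots,f_r\rangle=(f_1\times\dots\times f_r)_*\Delta_r .
\]
If $+$ denotes the group law of the first target, the definitions give
\begin{multline*}
\langle f+f',f_2,\dots,f_r\rangle-\langle f,f_2,\dots,f_r\rangle
-\langle f',f_2,\dots,f_r\rangle\\
=(+\times\mathrm{id})_*\langle f,f',f_2,\dots,f_r\rangle .
\end{multline*}
Theorem \ref{diag} then yields

\begin{cor}\label{multi}
The symbol $\langle f_1,f_2,f_3\rangle$ lies in $D$ and is additive in each
variable. The symbol $\langle f_1,f_2\rangle$ is additive in each variable
modulo $D$.
\end{cor}

\section{$n!$-divisibility}
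Let $X$ be an abelian variety and $\hat X$ its dual. We set $\bar A=A/D[2]$,
where $D[2]$ consists of the elements of $D$ killed by $2$. This is an ideal both
for the intersection product and for the Pontryagin product $*$. Divided powers
$\gamma_n$ on a graded ring are called \emph{graded} if $\gamma_n$ multiplies
degrees by $n$.

\begin{thm}\label{main}
Let $X$ be an abelian variety over $\F$.
\begin{enumerate}
\item There is a correspondence in $A(X\times\hat X)$ which induces a ring
isomorphism $\sF:(\bar A(X),\cdot)\to(\bar A(\hat X),*)$.
\item The ideal $\bar A^{>0}(X)$ has graded divided powers for the intersection
product.
\item For all $x\in CH^{>0}(X)$ and all $n$, the class $x^n$ is divisible by
$n!$ in $CH^*(X)[1/p]$.
\end{enumerate}
\end{thm}
\begin{proof}
We first construct a 1-cycle $\rho$ on $X\times\hat X$. Take a pointed curve
$C$ with pointed maps $f:C\to X$ and $f':C\to\hat X$. The class of
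$\langle f,f'\rangle$ is the K\"unneth component of $(f,f')_*[C]$ in
$H_1(X)\otimes H_1(\hat X)=\End(T)$. Up to a universal sign, it is the
realization of the endomorphism
\[
X\xrightarrow{f'^*}J(C)\xrightarrow{f_*}X .
\]
Let $I\subset\End(X)$ be the subgroup generated by these endomorphisms. The
identity is a Tate class. By Theorem \ref{one} (1) for $X\times\hat X$, it lies
in $I\otimes\Z_\ell$ for every $\ell\neq p$, hence in $I\otimes\Lambda$. So there
is a cycle
\[
\rho_0=\sum_in_i\langle f_i,f_i'\rangle\in A_1(X\times\hat X),
\qquad n_i\in\Lambda,
\]
whose class is the identity for every $\ell\neq p$. Its projections to $X$ and
$\hat X$ vanish.

By Corollary \ref{multi}, $[-1]_*\rho_0-\rho_0$ lies in $D$. Write it as
$2\rho_1$ with $\rho_1\in D$. After subtracting from $\rho_1$ its projections to
$X\times0$ and $0\times\hat X$, we may assume that these vanish. We set
$\rho=\rho_0+\rho_1$, so that $2\rho=\rho_0+[-1]_*\rho_0$.

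Let $\delta:X\to X\times X$ be the diagonal, and let
$i_{13},i_{23}:X\times\hat X\to X\times X\times\hat X$ be the coordinate
inclusions. Put $\partial=(\delta\times1)_*-i_{13*}-i_{23*}$. Expanding the
definitions, one finds $\partial\langle f,f'\rangle=\langle f,f,f'\rangle$. By
Corollary \ref{multi}, this class lies in $D$ and changes sign under $[-1]_*$.
Therefore
\begin{equation}\label{defect}
\partial\rho\in D[2].
\end{equation}
The same holds with the roles of $X$ and $\hat X$ exchanged.

Moonen and Polishchuk \cite[Theorem 1.6]{MP} show that, for an abelian variety
over any field, the cycles of positive dimension have divided powers $\gamma_j$
for the Pontryagin product, and that these commute with push-forward by
homomorphisms. Write $\exp(z)=\sum_{j\geq0}\gamma_j(z)$, so that
$\exp(z+z')=\exp(z)*\exp(z')$. Any divided powers satisfy
\begin{equation}\label{gD}
\gamma_j(z)=0\qquad\text{for }z\in D,\ j\geq2 .
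\end{equation}
Indeed, $z=j!\,z'$ with $z'\in D$, so $\gamma_j(z)$ is a multiple of the $j$-th
power of $z'$, which is zero.

We define $\sF$ by the correspondence $e=\exp(\rho)$. By \eqref{defect} and
\eqref{gD},
\begin{equation}\label{mult}
(\delta\times1)_*e=(i_{13*}e)*(i_{23*}e)
\quad\text{in }\bar A(X\times X\times\hat X).
\end{equation}
The right hand side is the push-forward of $e\times e$ under the addition of the
two factors $\hat X$. Letting both sides act on $x\times y$, we get
\[
\sF(x\cdot y)=\sF(x)*\sF(y).
\]
The projections of $e$ to $X$ and $\hat X$ are $\exp(0)=[0]$. Hence
$\sF(1)=[0]$, and the degree of $\sF(x)$ is the coefficient of $[X]$ in $x$.

To see that $\sF$ is bijective, restrict \eqref{mult} to $X\times X\times0$. By
base change, the left hand side gives $\delta_*u$ with $u=e|_{X\times0}$. The
right hand side gives the correspondence ${}^t\sF\circ[-1]_*\circ\sF$. Thus
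\[
{}^t\sF\,[-1]_*\,\sF(x)=u\cdot x .
\]
The component of $u$ in codimension $0$ is the coefficient of $[X\times\hat X]$
in $\gamma_{2g}(\rho)$. The class of $\rho$ is $\sum t_i\wedge t_i^\vee$ for
dual bases of $H_1(X)$ and $H_1(\hat X)$, and $*$ is the exterior product in
homology. So this coefficient is an $\ell$-adic unit for every $\ell\neq p$.
Hence $u$ is a unit and $\sF$ is injective. By symmetry,
$\sF\circ[-1]_*\circ{}^t\sF$ is multiplication by a unit as well, so $\sF$ is
surjective. This proves (1).

Let $I_0\subset A_0(\hat X)$ be the group of 0-cycles of degree $0$. Then $\sF$
maps $\bar A^{>0}(X)$ onto the image of $I_0\oplus A_{>0}(\hat X)$. As in
\cite{Es}, we use the class field theory of Kato and Saito \cite{KS}: the
Albanese map of an abelian variety over a finite field is injective. So
$I_0*I_0=0$. The ideal $\mathfrak a$ generated by $I_0$ has square zero, and we
give it the divided powers with $\gamma_j=0$ for $j\geq2$. For reasons of
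dimension, $\mathfrak a\cap A_{>0}=\mathfrak a*A_{>0}$. Divided powers on two
ideals always agree on their product, so here they glue to divided powers on
$\mathfrak a+A_{>0}=I_0\oplus A_{>0}$ \cite[Tag 07GQ]{St}. These descend to
$\bar A(\hat X)$ by \eqref{gD}, and we carry them over to $\bar A^{>0}(X)$ by
$\sF$.

We now make them graded. After localization at a prime $\ell$, giving divided
powers is equivalent to giving the map $\gamma=\gamma_\ell$, subject to
\begin{gather*}
\ell!\,\gamma(x)=x^\ell,\qquad\gamma(cx)=c^\ell\gamma(x),\\
\gamma(x+y)=\gamma(x)+\gamma(y)+\sum_{0<i<\ell}\frac{x^iy^{\ell-i}}{i!(\ell-i)!};
\end{gather*}
each $\gamma_n$ is then a unit times a product of iterates of $\gamma$
\cite[Tag 07GS]{St}. For $x$ of codimension $i$, let $\eta(x)$ be the sum of the
components of $\gamma(x)$ of codimension different from $\ell i$. The three
identities show that $\ell\eta=0$, that $\eta(cx)=c^\ell\eta(x)$ for homogeneous
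$c$, and that $\eta$ is additive in each degree. Extend $\eta$ additively. Since
$\ell\eta=0$, we have $\eta(cx)=c^\ell\eta(x)$ for all $c$. So $\gamma-\eta$
defines graded divided powers on the localization at $\ell$. The resulting
elements $\gamma_n(x)$ agree rationally, and equal $x^n/n!$ for $\ell>n$. They
therefore patch as $\ell$ varies. This proves (2).

Finally, (2) gives $x^n\in n!\,A(X)+D(X)$, and $D(X)$ is divisible. This proves
(3).
\end{proof}

\begin{thm}\label{finite}
Let $X$ be an abelian variety over a finite field of characteristic $p$. There
is a finite extension $k_0$ of this field such that, for every finite field
$k\supset k_0$:
\begin{enumerate}
\item the ideal $CH^{>0}(X_k)[1/2p]$ has graded divided powers;
\item $x^n$ is divisible by $n!$ in $CH^*(X_k)[1/p]$ for all
$x\in CH^{>0}(X_k)$ and all $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $k_0$ so that $\rho$ is defined over $k_0$ and the following relations
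hold there: the projections of $\rho$ vanish, and $\partial\rho$ and its analogue
for $\hat X$ are killed by $2$ and divisible by $2$. This is possible by
\eqref{defect}. Over $k$, we then have $\exp(\partial\rho)=[0]$ both in $A[1/2]$
and in $A/2$. So \eqref{mult} holds in these two theories, and in both of them
$\sF$ is a ring isomorphism, by the same proof. The relation $I_0*I_0=0$ holds
over $k$ by \cite{KS}. So (1) follows as before.

It remains to prove (2) after localization at $2$. For $z\in I_0$ and
$y\in A_{>0}(\hat X_k)$ we have $(z+y)^{*2}=2z*y+2\gamma_2(y)$. Applying
$\sF^{-1}$ modulo $2$, we find that each $x\in A^{>0}(X_k)$ satisfies $x^2=2x_1$
for some $x_1\in A^{>0}(X_k)$. Write $n=2n_1+n_0$ with $n_0\in\{0,1\}$. Then
$x^n=2^{n_1}x^{n_0}x_1^{n_1}$, while $v_2(n!)=n_1+v_2(n_1!)$. We conclude by
induction on $n$.
\end{proof}

\section{Remarks}
\begin{rmk}
If $p>g$, one need not invert $p$ in Theorem \ref{main} (3) and Theorem
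\ref{finite} (2). Indeed, $n!$ is prime to $p$ for $n\leq g$, and $x^n=0$ for
$n>g$.
\end{rmk}

\begin{rmk}
The construction of $\rho_0$ shows that multiplication by some power of $p$ on
$X$ factors through a product of Jacobians. In other words, every abelian variety
over $\F$ is a direct factor of a product of Jacobians up to an isogeny of
$p$-power degree. In contrast, \cite{EGS} shows that a very general principally
polarized complex abelian variety of dimension at least $4$ is not such a factor
up to an isogeny of odd degree, and that a very general complex cubic threefold
has no decomposition of the diagonal. Corollary \ref{cubic}, which Mboro
\cite{Mb} had deduced from the Tate conjecture for all surfaces, shows that this
obstruction to stable rationality always disappears on smooth reductions to $\F$
for odd $p$.
\end{rmk}

\begin{rmk}\label{limits}
Some loss at $2$ is to be expected in Theorem \ref{main} (1): by
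\cite[Theorem 3.11]{MP}, a factor $2$ cannot in general be removed from the
properties of a motivic Fourier transform, already for elliptic curves. The two
other restrictions come from our method. We exclude $\ell=p$ because the covering
$\tilde C\to C$ has to be \'etale. We enlarge the finite field because Proposition
\ref{dense} gives no control on the degree of the point $b'$. We also make no
claim about the integral Tate conjecture for cycles of dimension greater than $1$.
\end{rmk}

\end{document}
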